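\documentclass[11pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{remark}{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\Rec}{\textsc{Recolour}}

\title{Edge colourings below twice the degree: stability and algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give polynomial-time algorithms that count and sample the proper $q$-edge-colourings of a simple $n$-vertex graph, to any inverse polynomial accuracy, when the maximum degree is $\Delta=\Omega(\log n)$ and $q\ge\Delta+O(\Delta^{6/7}\log^{1/7}n)$. In particular, $(1+o(1))\Delta$ colours suffice when $\Delta=\omega(\log n)$, which is asymptotically optimal. Earlier algorithms for general graphs need at least $2\Delta$ colours. We assemble the graph by gluing dangling edges, show that every intermediate instance is stable under small pinnings, and compute the effect of each gluing from a truncated power series. For graphs of constant degree we obtain only a weaker approximation.
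\end{abstract}

\maketitle

\section{Introduction}

Approximate counting is often possible in almost the whole range where solutions are guaranteed to exist. Edge colourings have been a stubborn exception. A simple graph of maximum degree $\Delta$ has a proper edge colouring with $\Delta+1$ colours \cite{Viz64}, and deciding whether $\Delta$ colours suffice is NP-hard \cite{Hol81,LG83}. Yet the known counting and sampling algorithms for general graphs need at least twice as many colours.

Let $Z_q(G)$ be the number of proper $q$-edge-colourings of $G$. It is the partition function of a Holant problem on a domain of size $q$, with the ``all-different'' signature at each vertex, and it is \#P-hard to compute exactly \cite{CGW16}. Throughout, $G$ is a simple graph with $n\ge2$ vertices, $m\ge 1$ edges and maximum degree $\Delta<q$. We measure the surplus of colours by
\[
  \eps:=\min\{1/2,\;1-\Delta/q\}.
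\]
Our main result is as follows.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds whenever $0<\eta<1/2$ and
\begin{equation}\label{eq:main}
  \eps^7q\ge C\log(nq/\eta).
\end{equation}
\begin{enumerate}
\item A randomised algorithm approximates $Z_q(G)$ within a factor $1\pm\eta$, with probability at least $3/4$, in time polynomial in $n$, $q$ and $1/\eta$.
\item A randomised algorithm samples a proper $q$-edge-colouring within total variation distance $\eta$ of the uniform distribution, in time polynomial in $n$, $q$ and $1/\eta$.
\item A deterministic algorithm approximates $Z_q(G)$ within a factor $1\pm\eta$ in time\\ $\exp\bigl(O(\eps^{-1}\log^2(nq/\eta))\bigr)$.
\end{enumerate}
\end{theorem}

Earlier algorithms treat edge colourings as vertex colourings of the line graph.
\begin{itemize}
\item The general bounds of Jerrum \cite{Jer95} and Vigoda \cite{Vig00} need about $4\Delta$ and $\frac{11}{3}\Delta$ colours.
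\item Abdolazimi, Liu and Oveis Gharan \cite{ALO21} reached $(\frac{10}{3}+o(1))\Delta$.
\item Wang, Zhang and Zhang \cite{WZZ24} reached $(2+o(1))\Delta$. To our knowledge this is the best previous bound for general graphs.
\item Chen, Wang, Zhang and Zhang \cite{CWZZ25} gave a deterministic algorithm for $q\ge3\Delta$ on bounded degree graphs.
\end{itemize}
Close to $\Delta$, rapid mixing is known for trees \cite{DHP20,CCFV25}. The value $2\Delta$ is a natural barrier for methods that must handle arbitrary partial colourings. If $q\le2\Delta-2$, the neighbours of an edge can use up all the colours.

Theorem~\ref{thm:main} removes this barrier once the degree is at least logarithmic, with no assumption on girth, density or expansion.

\begin{theorem}\label{thm:log}
For every $t\ge1$ there is a constant $C_t$ such that, if
\[
  \Delta\ge C_t\log n\qquad\text{and}\qquad q\ge\Delta+C_t\,\Delta^{6/7}(\log n)^{1/7},
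\]
then proper $q$-edge-colourings can be counted and sampled with error $n^{-t}$ in randomised time polynomial in $n$ and $q$.
\end{theorem}

Thus, for each fixed $\gamma>0$, it is enough to have $(1+\gamma)\Delta$ colours when $\Delta$ is at least a large constant times $\log n$. The leading constant $1$ is optimal, since there are no colourings when $q<\Delta$. For vertex colourings, Hayes and Vigoda \cite{HV03} reached $(1+\gamma)\Delta$ under the same degree condition for graphs of girth at least $11$. Line graphs are far from satisfying that girth condition.

Condition \eqref{eq:main} bounds the error $\eta$ from below. So Theorem~\ref{thm:main} is not a fully polynomial approximation scheme, and it does not settle the problem for constant $\Delta$. In that regime we can estimate the entropy per vertex up to an error that is exponentially small in the degree.

\begin{theorem}\label{thm:const}
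There are absolute constants $c,C>0$ such that, if $\eps^7q\ge C\log q$, then a deterministic algorithm computes $\frac1n\log Z_q(G)$ with additive error at most $\exp(-c\eps^7q)$ in time $(nq)^{O(q)}$.
\end{theorem}

\subsection{Our techniques}

Our approach has some resemblance to the work of Guo, Liao, Lu and Zhang \cite{GLLZ21} on Boolean Holant problems. Following Ruelle \cite{Rue71}, they build an instance from isolated vertices by gluing dangling edges, and they control each gluing through a stability property. Holographic transformations \cite{Val08} widen the range of this property. Barvinok's method \cite{Bar16} then evaluates the partition function from logarithmically many terms of a power series. Our argument, on a large domain, has the following steps.
\begin{itemize}
\item Our stability property concerns only pinnings of size $O(\eps^6q)$. It says that after such a pinning, every admissible colour of every edge has probability close to $1/q$. We prove it directly, using a counting version of Vizing's fan argument \cite{Viz64}.
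\item Exchanging two colours is an orthogonal holographic transformation that fixes the all-different signature. We apply it along a single alternating path or cycle, where it is a Kempe switch.
\item Switching gives linear equations for the probabilities of pinnings, in the style of the Kirkwood--Salsburg equations \cite{Rue69}. The truncated system is solved by a power series that converges beyond the unit disc.
\end{itemize}
Unlike \cite{GLLZ21}, we do not obtain a zero-free region for the partition function itself.

Several other ingredients have precedents. Switchings have been used to estimate probabilities of small patterns in Latin rectangles, see for example \cite{AW25}. Efthymiou \cite{Eft16} samples colourings of sparse random graphs by adding edges one at a time and switching. We sum our series with the random walk method of von Neumann and Ulam \cite{FL50}. Our sampler corrects failed switches recursively, in the spirit of \cite{GMP05,AJ22}. The main contribution is to show that this can all be done in an arbitrary simple graph without ever pinning many edges.

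\section{Gluing and switching}

A \emph{network} on $q$ colours has $q$ edges at every vertex. An edge is either \emph{internal}, with two distinct ends, or \emph{dangling}, with one end. The internal edges must form a simple graph. The network has \emph{slack} $s$ if every vertex has at least $s$ dangling edges.

A \emph{colouring} assigns a colour in $[q]$ to each edge so that every vertex sees every colour exactly once. Let $\mu$ be the uniform distribution on colourings.

A \emph{pattern} $F$ assigns colours to some of the edges, so that edges with a common end get different colours. These edges are \emph{pinned}. We write $\abs F$ for their number and $V(F)$ for the set of their ends. A colour is \emph{fresh} if $F$ does not use it. A colour $a$ is \emph{admissible} for an unpinned edge $e$ if $F+(e,a)$ is again a pattern.

Let $\mu(F)$ be the probability that a colouring extends $F$. Let $\mu_F$ be the conditional distribution, and $\mu_F(e,a)$ the conditional probability that $e$ has colour $a$. We normalise by
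\[
  g(F):=q^{\abs F}\mu(F).
\]
Lemma~\ref{lem:spread} below shows that these quantities are well defined in all cases that we use.

Given $G$, let $N_0$ consist of $n$ isolated vertices with $q$ dangling edges each. For the $i$th edge $uv$ of $G$, obtain $N_i$ from $N_{i-1}$ by gluing a dangling edge $e_i$ at $u$ to a dangling edge $e_i'$ at $v$. Every $N_i$ has slack $\eps q$. Let $g_i$ be the value of $g$ in $N_{i-1}$ at the pattern that gives colour $1$ to both $e_i$ and $e_i'$.

\begin{lemma}\label{lem:glue}
We have
\[
  Z_q(G)=q^{-m}\prod_{v}\frac{q!}{(q-\deg v)!}\;\prod_{i=1}^m g_i.
\]
\end{lemma}
\begin{proof}
The network $N_0$ has $(q!)^n$ colourings, and $N_m$ has $Z_q(G)\prod_v(q-\deg v)!$. The colourings of $N_i$ are those of $N_{i-1}$ in which $e_i$ and $e_i'$ agree. By the symmetry of the colours, they form a fraction $q\cdot q^{-2}g_i$ of all colourings of $N_{i-1}$.
\end{proof}

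For two distinct colours $a$ and $b$, the edges with these colours split into \emph{$\{a,b\}$-components}. Each is a cycle, or a path whose two end edges are dangling. \emph{Switching} a component exchanges $a$ and $b$ on it.

Suppose that $a$ and $b$ are both admissible for $f$ given $F$. We say that $f$ is \emph{blocked} if its $\{a,b\}$-component contains an edge of $F$. Switching the component of $f$ is an involution on the colourings where $f$ is not blocked. Hence
\begin{equation}\label{eq:switch}
  \mu\bigl(F+(f,a),\ f\text{ not blocked}\bigr)=\mu\bigl(F+(f,b),\ f\text{ not blocked}\bigr).
\end{equation}

\section{Stability}

Fix a sufficiently small absolute constant $c_0>0$, and then a sufficiently large absolute constant $C_0$. From now on we assume $\eps^7q\ge C_0$ and put
\[
  \delta:=10^{-5}\eps^2,\qquad k_0:=\lfloor c_0\eps^6q\rfloor,\qquad k_1:=\frac{\eps^4q}{3000},\qquad p:=\frac{288}{\eps^3q}.
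\]
The goal of this section is the following property.

\begin{theorem}\label{thm:stable}
In a network with slack $\eps q$, let $F$ be a pattern with $\abs F\le k_0$, and let $a$ be admissible for $e$. Then
\[
  \frac{1-\delta}{q}\le\mu_F(e,a)\le\frac{1+\delta}{q}.
\]
In particular, $(1-\delta)^{\abs F}\le g(F)\le(1+\delta)^{\abs F}$.
\end{theorem}

We first prove a crude upper bound. We then use it to show that alternating paths are short, and hence that an edge is rarely blocked.

\subsection{A crude bound}

\begin{lemma}\label{lem:spread}
Consider a network on $q$ colours with slack $s$, where $s^2\ge16q$. Let $F$ be a pattern with $\abs F\le s/2$. Then some colouring extends $F$, and $\mu_F(e,a)\le36q^2/s^3$ for every unpinned edge $e$ and every colour $a$.
\end{lemma}
\begin{proof}
Let $H$ be a graph formed by some of the internal edges, including all the pinned ones. Let $X(H)$ be the set of proper edge colourings of $H$ that agree with $F$ and avoid, at each vertex, the colours of its pinned dangling edges. We claim that for every unpinned edge $e=wx$ of $H$,
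\begin{equation}\label{eq:fan}
  \abs{X(H-e)}\le\frac{36q^2}{s^3}\,\abs{X(H)}.
\end{equation}

Take $\sigma\in X(H-e)$. For a vertex $y$, let $M(y)$ be the set of fresh colours that are missing at $y$. Degrees in $H$ are at most $q-s$, so $\abs{M(y)}\ge s/2$.

If $\abs{M(x)\cap M(w)}\ge s/4$, then $\sigma$ has at least $s/4$ extensions in $X(H)$. There are at most $4\abs{X(H)}/s$ such $\sigma$.

Otherwise, let $Y$ be the set of neighbours $y\ne x$ of $w$ with $\sigma(wy)\in M(x)$. Since $H$ is simple, $\abs Y\ge s/4$. Consider triples $(y,c,d)$ with $y\in Y$, $c\in M(y)$ and $d\in M(w)$. Call a triple \emph{bad} if $c\neq d$ and a path coloured with $c$ and $d$ joins $y$ to $w$. Both $y$ and $w$ are then ends of the same maximal such path. So for each pair $(c,d)$, at most one $y$ is bad. The number of good triples is therefore at least
\[
  \abs{M(w)}\Bigl(\sum_{y\in Y}\abs{M(y)}-q\Bigr)\ge\frac s2\Bigl(\frac{s^2}{8}-q\Bigr)\ge\frac{s^3}{32}.
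\]

Given a good triple, exchange $c$ and $d$ on the maximal path with these colours that starts at $y$, doing nothing if $c=d$. Now $d$ is missing at both $y$ and $w$. The colour $\sigma(wy)$ differs from $c$ and $d$, so it is still missing at $x$. Move this colour from $wy$ to $e$, and give $wy$ the colour $d$. Only fresh colours were changed, so the result $\tau$ lies in $X(H)$.

From $\tau$, $y$ and $c$ we can read off $d=\tau(wy)$ and undo every step. Thus each $\tau$ arises at most $q^2$ times, and this case accounts for at most $32q^2\abs{X(H)}/s^3$ choices of $\sigma$. Adding the two cases proves \eqref{eq:fan}.

If $H$ consists of the pinned internal edges alone, then $\abs{X(H)}=1$. By \eqref{eq:fan}, $X(H)$ is non-empty for every $H$.

Now let $H$ contain all the internal edges. Every member of $X(H)$ extends to the dangling edges in the same positive number of ways. The members in which an internal edge $e$ has colour $a$ inject into $X(H-e)$, so \eqref{eq:fan} gives the bound for internal edges.

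Finally, each vertex has at least $s/2$ unpinned dangling edges. They are exchangeable under $\mu_F$, and at most one of them has colour $a$. So $\mu_F(e,a)\le2/s$ for a dangling edge $e$.
\end{proof}

We use the lemma with $s=\eps q/2$, for which the bound equals $p$. This value of $s$ is still valid after two whole colour classes have been removed from a network with slack $\eps q$.

\subsection{Alternating paths are short}

Let $\sigma$ be a colouring that extends $F$. The \emph{$(a,b)$-walk} from a vertex $w$ leaves $w$ along its edge of colour $a$, and then follows the colours $b$ and $a$ alternately. It stops just before an edge that is pinned, dangling or already used. Its \emph{length} is the number of edges that it traverses.

\begin{lemma}\label{lem:tail}
In a network with slack $\eps q$, let $L$ be the length of the $(a,b)$-walk from $w$. For every integer $\ell\ge0$ with $\abs F+\ell\le k_1$,
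\[
  \mu_F(L\ge\ell)\le2\exp(-\eps\ell/8).
\]
\end{lemma}
\begin{proof}
We show that $\mu_F(L\ge2)\le1-\eps/4$ whenever $\abs F\le k_1$. This suffices, because conditioning on the first $2i$ edges of the walk just adds them to the pattern. It gives $\mu_F(L\ge\ell)\le(1-\eps/4)^{\lfloor\ell/2\rfloor}$.

For a colour $c\ne a$, let $E_c$ be the event that the edge of colour $a$ at $w$ is an unpinned internal edge $wx$, and that the edge of colour $c$ at $x$ is internal. We must bound $\mu_F(E_b)$.

In any colouring, at most $(1-\eps)q$ of the events $E_c$ occur. Hence some fresh colour $c\notin\{a,b\}$ satisfies
\[
  \mu_F(E_c)\le\frac{(1-\eps)q}{q-\abs F-2}\le1-\frac\eps2 .
\]

Let $W$ be the set of end vertices of the $\{b,c\}$-paths that contain a pinned edge. Then $\abs W\le2\abs F$. On $E_b\setminus E_c$, the vertex $x$ is an end vertex of its $\{b,c\}$-component. If $x\notin W$, switching this component preserves $F$ and does not change $x$. It maps the colouring injectively into $E_c\setminus E_b$. Therefore $\mu_F(E_b)-\mu_F(E_c)$ is at most the probability that an unpinned edge from $w$ to $W$ has colour $a$.

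To bound this probability, condition on the colour classes of $b$ and $c$. They determine $W$. The remaining edges carry a uniform colouring of a network on $q-2$ colours, conditioned on the rest of $F$. At most $2\abs F$ edges join $w$ to $W$, so Lemma~\ref{lem:spread} bounds the probability by $2\abs Fp\le\eps/4$. Thus $\mu_F(E_b)\le1-\eps/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Let $b\ne a$ also be admissible for $e$. We bound the probability under $\mu_{F+(e,a)}$ that $e$ is blocked.

No edge of $F$ at an end of $e$ has colour $a$ or $b$. So if $e$ is blocked, the $(b,a)$-walk from one of its ends traverses an edge leading to $V(F)$. Given the first $i$ edges of the walk, the next one leads to $V(F)$ with probability at most $2\abs Fp$, by Lemma~\ref{lem:spread}.

Put $\ell_0=\lfloor k_1/2\rfloor$. By Lemma~\ref{lem:tail}, the probability that $e$ is blocked is at most
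\[
  2\Bigl(2\abs Fp\sum_{i\ge0}2\exp(-\eps i/8)+2\exp(-\eps\ell_0/8)\Bigr)
  \le\frac{72\abs Fp}{\eps}+4\exp(-\eps\ell_0/8).
\]
The first term on the right is $O(c_0\eps^2)$, and the second is $\exp(-\Omega(C_0\eps^{-2}))$. For our choice of constants, their sum is at most $\delta/4$.

The same bound holds with $a$ and $b$ exchanged. By \eqref{eq:switch}, we get $\mu_F(e,a)\ge(1-\delta/4)\mu_F(e,b)$ for any two admissible colours. The number of admissible colours lies between $q-\abs F\ge(1-\delta/4)q$ and $q$, and their probabilities sum to $1$. This gives the bounds on $\mu_F(e,a)$. The bounds on $g(F)$ follow from the chain rule.
\end{proof}

\section{A truncated series for the marginals}\label{sec:series}

In this section we fix a network with $n$ vertices and slack $\eps q$, and show how to compute $g(F)$ for small patterns. Put
\[
  \lambda:=1+\eps/2,\qquad D:=\lfloor(1-\eps)q\rfloor.
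\]

\subsection{The linear equations}

Let $F$ be a pattern of size $j$, where $1\le j\le k_0$. Write $F=F_0+(f,a)$, where $f$ is the last pinned edge in some fixed order. Let $B$ be the set of colours $b\ne a$ that are admissible for $f$ given $F_0$. Put $r=q-1-\abs B$, so that $0\le r\le j$.

For $b\in B$ and $c\in\{a,b\}$, put $F_c=F_0+(f,c)$. Let $\pi_{b,c}$ be the probability that a colouring extends $F_c$ and that the $\{a,b\}$-component of $f$ contains an edge of $F_0$. By \eqref{eq:switch},
\[
  \mu(F)-\mu(F_b)=\pi_{b,a}-\pi_{b,b}.
\]
We sum this over $B$, use $\mu(F_0)=\mu(F)+\sum_{b\in B}\mu(F_b)$, and multiply by $q^{j-1}$. The result is
\begin{equation}\label{eq:rec}
  g(F)=g(F_0)+\frac rq\,g(F)+q^{j-1}\sum_{b\in B}(\pi_{b,a}-\pi_{b,b}).
\end{equation}

Next we expand $\pi_{b,c}$. An \emph{arm} at an end $u$ of $f$ is a path $P$ of $\ell\ge1$ internal edges starting at $u$, with the following properties.
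\begin{itemize}
\item No edge of $P$ is pinned in $F_c$.
\item $P$ is coloured alternately with $a$ and $b$, and $F_c+P$ is a pattern.
\item The last vertex of $P$ lies on an edge of $F_0$ with colour $a$ or $b$.
\end{itemize}
In a colouring that extends $F_c$, the alternating walk from $u$ that leads away from $f$ stops at an edge of $F_0$ exactly when the colouring extends an arm at $u$. That arm is then unique. If the colouring extends arms at both ends of $f$, they are edge-disjoint, since each stops at the first pinned edge in its direction. By inclusion--exclusion,
\begin{equation}\label{eq:arms}
  \pi_{b,c}=\sum_P\mu(F_c+P)-\sum_{P,P'}\mu(F_c+P+P').
\end{equation}
The first sum is over arms at either end of $f$. The second is over edge-disjoint pairs, with one arm at each end, for which $F_c+P+P'$ is a pattern. It is empty if $f$ is dangling.

Substituting \eqref{eq:arms} into \eqref{eq:rec} expresses $g(F)$ as a sum of terms. A term whose arms have total length $\ell$ has the form $\pm q^{-1-\ell}g(F')$, where $\abs{F'}=j+\ell$.

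Fix $k\le k_0$ and keep only the terms with $\abs{F'}\le k$. For $1\le\abs F\le k$, this gives
\begin{equation}\label{eq:system}
  g(F)=\sum_{\abs{F'}\le k}T(F,F')\,g(F')+R(F),
\end{equation}
where $R(F)$ collects the discarded terms. The matrix $T$ is explicit. We set its row for the empty pattern to zero, and recall that $g(\emptyset)=1$.

\begin{lemma}\label{lem:contract}
For $1\le\abs F\le k$,
\[
  \sum_{F'}\abs{T(F,F')}\,\lambda^{\abs{F'}-\abs F}\le1-\frac\eps4
  \qquad\text{and}\qquad
  \abs{R(F)}\le16\,\lambda^{\abs F}\exp(-\eps k/16).
\]
\end{lemma}
\begin{proof}
An arm of length $\ell$ at $u$ is determined by its first $\ell-1$ edges and its last vertex, because the internal edges form a simple graph. The last vertex lies in $V(F_0)$. So there are at most $2jD^{\ell-1}$ such arms. Put
\[
  \theta:=\sum_{\ell\ge1}2jD^{\ell-1}\Bigl(\frac\lambda q\Bigr)^{\ell}
  \le\frac{2j\lambda}{q\,(1-\lambda(1-\eps))}\le\frac{5j}{\eps q}.
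\]
There are at most $q$ choices for $b$ and two for $c$. The first sum in the lemma is therefore at most
\begin{equation}\label{eq:total}
  \lambda^{-1}+\frac rq+2(2\theta+\theta^2).
\end{equation}
Since $\lambda^{-1}\le1-2\eps/5$ and $r\le j\le c_0\eps^6q$, this is at most $1-\eps/4$.

For the remainder, fix $b$ and $c$. In every discarded term, some arm has length at least $(k-j)/2$. The terms with a single arm at a given end of $f$ correspond to disjoint events, and so do the terms with two arms. By Lemma~\ref{lem:tail}, the discarded part of \eqref{eq:arms} has absolute value at most
\[
  (2+2+4)\exp(-\eps(k-j)/16)\,\mu(F_c).
\]
Theorem~\ref{thm:stable} gives $\mu(F_c)\le(1+\delta)^jq^{-j}$. Summing over $b$ and $c$,
\[
  \abs{R(F)}\le16(1+\delta)^j\exp(-\eps(k-j)/16).
\]
The claim follows since $(1+\delta)\exp(\eps/16)\le\lambda$.
\end{proof}

\subsection{Summing the series}

By Lemma~\ref{lem:contract}, $T$ has norm at most $1-\eps/4$ for the supremum norm with weights $\lambda^{\abs F}$. Thus $\det(I-zT)$ has no zero in the disc $\abs z<(1-\eps/4)^{-1}$, and the series
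\[
  S_F(z):=\sum_{t\ge0}T^t(F,\emptyset)\,z^t
\]
converges there. Its coefficients satisfy
\begin{equation}\label{eq:coef}
  \abs{T^t(F,\emptyset)}\le\lambda^{\abs F}(1-\eps/4)^t.
\end{equation}
The values $S_F(1)$ solve \eqref{eq:system} with $R=0$, and $S_\emptyset(1)=1$. Hence
\begin{equation}\label{eq:error}
  \abs{g(F)-S_F(1)}\le\frac{64}{\eps}\,\lambda^{\abs F}\exp(-\eps k/16).
\end{equation}

\begin{proposition}\label{prop:oracle}
Let $h\ge1$ and $0<\xi<1/2$, and suppose that
\[
  k:=\Bigl\lceil16h+\frac{16}{\eps}\log\frac{640}{\eps\xi}\Bigr\rceil\le k_0.
\]
For any pattern with $\abs F\le h$, we can approximate $g(F)$ within a factor $1\pm\xi$
\begin{enumerate}
\item deterministically, in time $(nq)^{O(k)}$; and
\item with probability at least $1-\xi$, in time polynomial in $n$, $q$, $\exp(\eps h)$ and $1/\xi$.
\end{enumerate}
\end{proposition}
\begin{proof}
Theorem~\ref{thm:stable} gives $g(F)\ge\lambda^{-h}$, and $\lambda^2\le\exp(\eps)$. By \eqref{eq:error}, $S_F(1)$ has relative error at most $\xi/10$. By \eqref{eq:coef}, cutting the series after $t_0=O(k)$ terms adds a relative error of at most $\xi/10$.

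The matrix $T$ has at most $(nq^2+1)^k$ rows. Each row can be computed by enumerating its arms. This proves (1).

For (2), run the following random walk on patterns, starting at $F$. From a non-empty pattern $F_1$, choose a term $\kappa\,g(F_2)$ in its equation with probability $\abs\kappa\lambda^{\abs{F_2}-\abs{F_1}}$, and move to $F_2$. With the remaining probability, stop and output $0$. If the walk reaches $\emptyset$ within $t_0$ steps, output $\lambda^{\abs F}$ times the product of the signs of the chosen coefficients. Otherwise output $0$.

The powers of $\lambda$ telescope, so the expected output is $\sum_{t\le t_0}T^t(F,\emptyset)$.

Each step takes polynomial time. First choose the kind of term according to the summands of \eqref{eq:total}. For a term with arms, choose $b\in[q]$, $c\in\{a,b\}$ and the end of $f$ uniformly, and choose each length $\ell$ with probability proportional to its summand in $\theta$. Then choose $\ell-1$ uniform indices in $[D]$ for the first edges of the arm, and one in $[2j]$ for its last vertex. Fix an encoding in which each arm has exactly one such description. If the choices do not describe a retained term, stop and output $0$.

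The output has absolute value at most $\lambda^h$. By Hoeffding's inequality, the average of $O(\lambda^{4h}\xi^{-2}\log(2/\xi))$ independent runs has the required accuracy.
\end{proof}

Since $\mu_F(e,a)=g(F+(e,a))/(q\,g(F))$ for admissible $a$, the proposition also gives the marginals under small patterns.

\section{Sampling}\label{sec:sampling}

Counting does not reduce to sampling, or conversely, in the usual way here, because we cannot pin many edges. Instead we carry a uniform colouring along the sequence $N_0,\dots,N_m$. The basic operation changes the colour of one edge while keeping the distribution exact.

We first describe an ideal procedure that knows the marginals exactly. It has a parameter $h$ with $2\le h\le k_0$.

Suppose that $\abs F<h$ and that $a$ and $b$ are admissible for $f$. The procedure $\Rec(F,f,a,b)$ will turn a sample $\sigma$ from $\mu_{F+(f,a)}$ into a sample from $\mu_{F+(f,b)}$. It provides two further operations.
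\begin{itemize}
\item To \emph{unpin} $(f,a)$, draw $b$ from $\mu_F(f,\cdot)$ and call $\Rec(F,f,a,b)$. This turns $\mu_{F+(f,a)}$ into $\mu_F$.
\item To \emph{pin} $(f,b)$, call $\Rec(F,f,\sigma(f),b)$. This turns $\mu_F$ into $\mu_{F+(f,b)}$.
\end{itemize}

If $a=b$, then $\Rec$ returns $\sigma$. Otherwise it sets
\[
  A=F+(f,a),\qquad B=F+(f,b),\qquad S=\{f\}.
\]
While some vertex meets exactly one edge of $S$, it takes the first such vertex $x$ and performs the following \emph{round}.
\begin{enumerate}
\item If $\abs A\ge h$, \emph{give up}.
\item Let $c$ and $c'$ be the colours of that edge in $A$ and $B$, so that $\{c,c'\}=\{a,b\}$. Let $\alpha$ be the law under $\mu_A$ of the edge of colour $c'$ at $x$. Let $\beta$ be the law under $\mu_B$ of the edge of colour $c$ at $x$.
\item Let $e$ be the edge at $x$ with $\sigma(e)=c'$. With probability $\min\{1,\beta(e)/\alpha(e)\}$, put $e'=e$. Otherwise draw $e'$ with probability proportional to $(\beta-\alpha)_+$.
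\item Add $(e,c')$ to $A$ and $(e',c)$ to $B$. If $e=e'$, add $e$ to $S$.
\item If $e\ne e'$, unpin the pairs of $A\setminus F$ one at a time, then pin the pairs of $B\setminus F$ one at a time, and return the result.
\end{enumerate}
When no such vertex remains, the procedure switches $a$ and $b$ on $S$ and returns.

A call at recursion depth $h$ gives up at once. In the ideal procedure, giving up means returning an exact sample from $\mu_B$.

At the start of a round, $A$ and $B$ are both patterns. So no edge of $F$ at $x$ has colour $a$ or $b$. In particular, $e$ and $e'$ are not yet pinned.

\begin{lemma}\label{lem:recolour}
If $\sigma$ has law $\mu_{F+(f,a)}$, then the output of the ideal procedure has law $\mu_{F+(f,b)}$. The expected number of calls is at most $2$. The probability that some call gives up is at most
\[
  10\exp(-\eps(h-\abs F)/32)+2^{-h}.
\]
\end{lemma}
\begin{proof}
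We use induction on the remaining recursion depth.

Given the rounds so far, $\sigma$ has law $\mu_A$. So $e$ has law $\alpha$, and step (3) is an optimal coupling in which $e'$ has law $\beta$. It follows that $\mu_B$ is a martingale over the rounds.

For the first claim, it remains to check that the output has law $\mu_B$ given the rounds of this call. After step (5), this holds by induction. After giving up, it holds by definition. If the loop ends, then $S$ is a whole $\{a,b\}$-component that contains no edge of $F$. Switching it is a bijection from the extensions of $A$ to those of $B$.

Next we bound the probability that $e\ne e'$ in a given round. At most $3h$ edges at $x$ are pinned or lead to $V(A)$. Every other edge at $x$ has probability at least $(1-\delta)/q$ under both $\alpha$ and $\beta$, by Theorem~\ref{thm:stable}. So $e\neq e'$ with conditional probability at most $\delta+3h/q\le2\delta$.

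If round $\ell$ is reached, the alternating walks from the ends of $f$ have total length at least $\ell-3$. By Lemma~\ref{lem:tail}, this has probability at most $5\exp(-\eps\ell/16)$. Thus step (5) is executed in round $\ell$ with probability at most $10\delta\exp(-\eps\ell/16)$.

That step makes $2(\ell+1)$ calls, each with a base pattern of size at most $\abs F+\ell<h$. The input of each has the correct law, given its arguments and the rounds of its parent. By the choice of $\delta$,
\begin{equation}\label{eq:branch}
  \sum_{\ell\ge1}20\delta(\ell+1)\exp(-\eps\ell/32)\le20\delta\Bigl(\frac{33}{\eps}\Bigr)^2\le\frac12 .
\end{equation}
In particular, the expected number of calls at depth $t$ is at most $2^{-t}$. This bounds both the total number of calls and the probability of reaching depth $h$.

Finally, put $j=\abs F$. We claim that the expected number of calls that give up in step (1) is at most $10\exp(-\eps(h-j)/32)$. The present call does so only in round $h-j$. By induction, the expectation is at most
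\[
  5\exp\Bigl(-\frac{\eps(h-j)}{16}\Bigr)
  +\sum_{\ell\ge1}20\delta(\ell+1)\exp\Bigl(-\frac{\eps\ell}{16}\Bigr)\cdot10\exp\Bigl(-\frac{\eps(h-j-\ell)}{32}\Bigr).
\]
The claim follows from \eqref{eq:branch}.
\end{proof}

The random choices are not sensitive to small errors in the marginals.

\begin{lemma}\label{lem:robust}
Suppose that the marginals are known within a factor $1\pm O(\xi)$. Then each random choice of the ideal procedure can be simulated within total variation distance $O(q\xi)$, whatever the earlier choices were.
\end{lemma}
\begin{proof}
This is clear for the colour drawn when unpinning.

In step (3), let $\rho=(1-\beta(e)/\alpha(e))_+$, and let $\tau$ be the total variation distance between $\alpha$ and $\beta$. Using the approximate marginals changes $\rho$ by $O(\xi)$. If $\tau>0$, it changes the distribution proportional to $(\beta-\alpha)_+$ by $O(\xi/\tau)$ in total variation.

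That distribution is used with probability $\rho$. Since $\alpha(e)\ge1/(2q)$ by Theorem~\ref{thm:stable}, we have $\rho\le\tau/\alpha(e)\le2q\tau$. The total error is $O(q\xi)$.
\end{proof}

\section{Proof of the main theorems}

We now combine the results above. Condition \eqref{eq:main} with a large $C$ implies $\eps^7q\ge C_0$ and $1/\eps\le q$. It also ensures that any fixed multiple of $\eps^{-1}\log(nq/\eta)$ is at most $k_0$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For (1) and (3), apply Proposition~\ref{prop:oracle} to each factor $g_i$ in Lemma~\ref{lem:glue}, with $h=2$ and $\xi=\eta/(4m)$. Then $k=O(\eps^{-1}\log(nq/\eta))$, so $k\le k_0$. The product has relative error at most $\eta$. In the randomised case, it fails with probability at most $m\xi<1/4$.

For (2), colour $N_0$ by choosing an independent uniform permutation at each vertex. Suppose that $\sigma$ is a uniform colouring of $N_{i-1}$. Read $a=\sigma(e_i)$ and $b=\sigma(e_i')$, and call
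\[
  \Rec\bigl(\{(e_i',b)\},\,e_i,\,a,\,b\bigr).
\]
Given $b$, the output of the ideal procedure is uniform among the colourings in which $e_i$ and $e_i'$ both have colour $b$. The colour $b$ is uniform, and these $q$ sets of colourings have equal size. So the output is a uniform colouring of $N_i$. After $m$ steps, discarding the dangling edges leaves a uniform proper edge colouring of $G$.

Take
\[
  h=\lceil32\eps^{-1}\log(100m/\eta)\rceil+1.
\]
By Lemma~\ref{lem:recolour}, some call gives up with probability at most $\eta/5$. By Markov's inequality, there are more than $20m/\eta$ calls with probability at most $\eta/10$. In either event, the actual algorithm stops and outputs any proper edge colouring.

The actual algorithm obtains its marginals from Proposition~\ref{prop:oracle}, with $\xi=\eta^2/(C'mhq)$ for a large absolute constant $C'$. Again $k=O(\eps^{-1}\log(nq/\eta))\le k_0$, and $\exp(\eps h)$ is polynomial in $m/\eta$.

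Each call involves at most $h+1$ random choices, and each choice needs $O(q)$ estimates. By Lemma~\ref{lem:robust} and a union bound, the actual and ideal runs can be coupled so that their first $20m/\eta$ calls agree, except with probability
\[
  O\bigl((m/\eta)\,hq\xi\bigr)\le\eta/2.
\]
The total error is less than $\eta$, and the running time is polynomial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:log}]
Take $\eta=n^{-t}/2$. If $q\le2\Delta$, then
\[
  \eps^7q=\frac{(q-\Delta)^7}{q^6}\ge\frac{C_t^7\log n}{64},
\]
while $\log(nq/\eta)=O(t\log n)$. If $q>2\Delta$, then $\eps^7q=q/128$ and $q>2C_t\log n$. In both cases, \eqref{eq:main} holds when $C_t$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:const}]
Apply the deterministic part of Proposition~\ref{prop:oracle} to each $g_i$, with $h=2$ and $\xi=\exp(-c_0\eps^7q/32)$. The hypothesis $\eps^7q\ge C\log q$ gives $k\le k_0\le q$. By Lemma~\ref{lem:glue}, the error in $\log Z_q(G)$ is at most
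\[
  2m\xi\le nq\xi\le n\exp(-c_0\eps^7q/64).\qedhere
\]
\end{proof}

\begin{remark}
Some restriction on parallel edges is necessary. A triangle with $\Delta/2$ parallel edges on each side has no proper edge colouring with fewer than $3\Delta/2$ colours.
\end{remark}

The case left open is a fully polynomial scheme for constant $\Delta$ and $(1+\gamma)\Delta$ colours. The obstacle is the remainder $R$ in \eqref{eq:system}. To make it polynomially small, we need patterns of size about $\eps^{-1}\log n$. For constant $q$, such patterns can fail to extend to any colouring, so Theorem~\ref{thm:stable} cannot hold for them as stated.

\end{document}
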